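\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caP}{\mathcal{P}}
\DeclareMathOperator{\pr}{pr}
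\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[The unitary dual beyond $\rho/2$]
{Unitary representations of real reductive groups:\\ classification beyond $\rho/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G(\bbR)$ be a connected linear reductive group with no factor of type $G_2$. We classify its irreducible unitary representations whose infinitesimal character is real and exceeds $1/2$ on every simple coroot. They are cohomologically induced, in the good range, from unitary characters and spherical complementary series of ${\rm SO}(n,1)$ and ${\rm SU}(n,1)$. The bound $1/2$ is sharp, and there is a version for all finite covering groups. This extends Salamanca-Riba's classification of the strongly regular unitary representations. It rests on a new necessary condition for unitarity, which strengthens the fundamental parallelepiped theorem of Davis and Mason-Brown. We deduce the conjecture of Pantano, Paul and Salamanca-Riba on genuine $\omega$-regular representations of metaplectic groups, and Dong's conjecture on scattered representations with Dirac cohomology.
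\end{abstract}

\maketitle

\section{Introduction}

Few parts of the non-tempered unitary dual have a description valid for all real reductive groups, and the known ones go back to Parthasarathy's Dirac operator inequality. Vogan and Zuckerman \cite{VZ} used it to classify the unitary representations with $(\frg,K)$-cohomology. Salamanca-Riba \cite{Sa} then proved that an irreducible unitary module is an $A_\frq(\lambda)$ in the good range whenever its infinitesimal character $\Lambda$ is real and \emph{strongly regular}, meaning that $\Lambda-\rho$ is dominant.

Below $\rho$, the general results are reduction theorems. Dong \cite{D} showed that, up to finitely many \emph{scattered} exceptions, the unitary modules with non-zero Dirac cohomology are cohomologically induced in the good range. Building on the Hodge theory of \cite{ScV,DV}, Davis and Mason-Brown \cite{DM1} proved the fundamental parallelepiped (FPP) conjecture: a unitary module with real infinitesimal character is cohomologically induced in the weakly good range unless $\langle\Lambda,\alpha^\vee\rangle\le 1$ for every simple root $\alpha$. See also \cite{M}. These results leave open which modules inside the parallelepiped are unitary. Salamanca-Riba's theorem gives the answer at the vertex $\rho$, and Vogan's work on isolated representations \cite{V07} concerns an unspecified neighbourhood of that vertex. Our main aim is to give the answer all the way down to the center $\rho/2$.

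We now fix the setting. Let $G$ be a complex connected reductive algebraic group. Let $G(\bbR)$ be a connected finite cover of the identity component of a real form of $G$. We call $G(\bbR)$ \emph{linear} if the cover is trivial. Let $\theta$ be a Cartan involution, with Cartan decomposition $\frg_0=\frk_0\oplus\frp_0$ and maximal compact subgroup $K(\bbR)$. Complexifications are written $\frg,\frk,\frp,K$. Let $\frh$ be the abstract Cartan subalgebra, with positive roots $\Delta^+$, simple roots $\Pi$, fundamental weights $\varpi_\alpha$ and Weyl group $W$. A real infinitesimal character will always be represented by its dominant member $\Lambda$, and we put
$$
t_\alpha=\langle\Lambda,\alpha^\vee\rangle,\qquad \alpha\in\Pi .
$$
For a $\theta$-stable parabolic subalgebra $\frq=\frl+\fru$, we write $\caL_S$ for cohomological induction in degree $S=\dim(\fru\cap\frk)$, as in \cite{KV}. The case $\frq=\frg$ is allowed.

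\medskip
\noindent\textbf{Theorem A.}
\emph{Let $\pi$ be an irreducible $(\frg,K(\bbR))$-module with real infinitesimal character $\Lambda$.}

(a) \emph{Assume that $G(\bbR)$ is linear, that $\frg$ has no simple ideal of type $G_2$, and that
\begin{equation}\label{half}
t_\alpha>\tfrac12\quad\text{for all }\alpha\in\Pi .
\end{equation}
Then $\pi$ is unitary if and only if $\pi\cong\caL_S(Z)$, where $Z$ is an irreducible unitary module in the good range with the following property. Each simple ideal of $\frl_0$ either acts trivially on $Z$, or is isomorphic to $\so(n,1)$ or $\su(n,1)$ and acts through a spherical complementary series.}

(b) \emph{Let $G(\bbR)$ be arbitrary. Assume that $\Lambda$ is regular and that
\begin{equation}\label{edge}
t_\beta>-\langle\alpha,\beta^\vee\rangle(1-t_\alpha)\quad\text{for all distinct }\alpha,\beta\in\Pi .
\end{equation}
Then the same conclusion holds, with ``a spherical complementary series'' replaced by ``a unitary Langlands quotient of a principal series induced from a character''.}
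\medskip

The rank one representations in the theorem are classically known \cite{Ko,Kr}, so the classification is explicit. For simply laced $\frg$, condition \eqref{edge} says that $t_\alpha+t_\beta>1$ on each edge of the Dynkin diagram, and it is weaker than \eqref{half}. In general \eqref{edge} holds if all $t_\alpha>3/4$, and $2/3$ is enough in the absence of $G_2$.

The strict inequality in \eqref{half} cannot be relaxed. For ${\rm SL}(3,\bbR)$, the module unitarily induced from the trivial character of a maximal parabolic subgroup has infinitesimal character $\rho/2$, and it is not on the list. The oscillator representation shows the same for \eqref{edge}. The scattered representations of complex groups studied in \cite{BDW}, apart from the trivial one, all lie on the boundary of the region \eqref{half}.

Theorem A comes from a necessary condition for unitarity. To state it, take $G$ semisimple and simply connected, with flag variety $\caB$. Write $\pi=\Gamma(\caM)$, where $\caM$ is a simple $K$-equivariant $\caD_\Lambda$-module. Its support is the closure $\overline Q$ of a $K$-orbit. A dominant weight $\mu$ gives a line bundle $\caO(\mu)$, whose sections define a morphism $\varphi_\mu$ from $\caB$ to a projective space. Put
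$$
\caB^\mu=\{x\in\caB\mid \varphi_\mu(\theta x)=\varphi_\mu(x)\},\qquad \caM(-\mu)=\caM\otimes\caO(-\mu).
$$
For $J\subseteq\Pi$, let $\pr_J:\caB\to\caP_J$ be the projection to the variety of parabolic subalgebras whose Levi factor has simple roots $J$.

\medskip
\noindent\textbf{Theorem B.}
\emph{Let $\pi=\Gamma(\caM)$ be irreducible and unitary, with real infinitesimal character $\Lambda$. Let $\mu$ be a dominant weight such that
$$
\langle\Lambda-\mu,\gamma^\vee\rangle>-1\ \text{ for all }\gamma\in\Delta^+,\qquad\text{and}\qquad \Gamma(\caM(-\mu))\neq0 .
$$
Put $N=\{\gamma\in\Delta^+\mid\langle\Lambda-\mu,\gamma^\vee\rangle<0\}$, and let $J$ be the smallest subset of $\Pi$ whose span contains $N$. Then
\begin{equation}\label{support}
\pr_J(\overline Q\cap\caB^\mu)=\pr_J(\overline Q).
\end{equation}
If moreover $G(\bbR)$ is linear and split and $\overline Q=\caB$, then $\codim\caB^\mu\le|N|$.}
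\medskip

The second hypothesis follows from the first when $\Lambda-\mu$ is regular. When $N$ is empty, \eqref{support} says that $Q\subseteq\caB^\mu$. This gives the FPP theorem, and our argument in that case is essentially the one in \cite{DM1}. The new point is that $\Lambda-\mu$ may leave the dominant chamber. The lowest Hodge piece of $\caM(-\mu)$ may then have no sections. We work instead with a section of a higher piece, and we control its symbol by means of intertwining functors.

We give three applications. The first shows how far Theorem B goes beyond the FPP bound.

\medskip
\noindent\textbf{Corollary C.}
\emph{Let $G(\bbR)$ be linear, simple and split. Let $\pi$ be a unitary Langlands quotient of a minimal principal series, with real infinitesimal character $\Lambda$. If $\langle\Lambda,\gamma^\vee\rangle\notin\{0,1\}$ for all $\gamma\in\Delta^+$, then $\langle\Lambda,\gamma^\vee\rangle\le2$ for all $\gamma\in\Delta^+$.}
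\medskip

For $E_8$, this leaves at most $256$ of the $696729600$ open alcoves of the parallelepiped. In the spherical case the unitary alcoves were listed type by type in \cite{BC}. We believe that the role of the doubled alcove there was first noticed by J.-K.~Yu.

Next, a module of the metaplectic group ${\rm Mp}(2n,\bbR)$ is called \emph{$\omega$-regular} if $\Lambda$ is real and $\Lambda-(n-\frac12,\dots,\frac32,\frac12)$ is dominant. The following statement was conjectured by Pantano, Paul and Salamanca-Riba \cite{PPS}, who proved it for $n=2$.

\medskip
\noindent\textbf{Corollary D.}
\emph{An irreducible genuine $\omega$-regular module of ${\rm Mp}(2n,\bbR)$ is unitary if and only if it is isomorphic to $\caL_S(Z)$, where $\frl_0=\bigoplus_i\fru(p_i,q_i)\oplus\mathfrak{sp}(2m,\bbR)$ with $m\geq 0$, the module $Z$ is in the good range, and $Z$ is the product of a unitary character with an irreducible component of an oscillator representation of ${\rm Mp}(2m,\bbR)$.}
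\medskip

Finally, we confirm Conjecture B of \cite{D}. This needs only the case $N=\emptyset$ of Theorem B, so it could also be deduced from \cite{DM1}.

\medskip
\noindent\textbf{Corollary E.}
\emph{Let $\pi$ be a scattered representation in the sense of \cite{D}. Then every $K(\bbR)$-type contributing to the Dirac cohomology of $\pi$ is unitarily small.}
\medskip

We do not classify the scattered representations themselves. Many of them have singular infinitesimal character, and Theorem A does not reach those.

Section 2 recalls the results that we use. Theorem B is proved in Section 3 and Theorem A in Section 4. Sections 5, 6 and 7 treat the three corollaries.

\section{Preliminaries}

Unless stated otherwise, $G$ is semisimple and simply connected. We write $\pr_\alpha:\caB\to\caP_\alpha$ for the $\mathbb P^1$-bundle attached to $\alpha\in\Pi$. A subset of $\caB$ is \emph{$\alpha$-saturated} if it is a union of fibers of $\pr_\alpha$.

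\subsection{Localization}\label{sec-loc}
We normalize twisted differential operators so that $\caD_{\mu+\rho}$ acts on $\caO(\mu)$. Thus $\caM(-\mu)$ is a $\caD_{\Lambda-\mu}$-module. The following facts can be found in \cite{BB1,Ka,Mi}.

\begin{thm}\label{thm-BB}
Let $\lambda$ be real, and assume that $\langle\lambda,\gamma^\vee\rangle$ is not a negative integer for any $\gamma\in\Delta^+$. Let $\caN$ be a simple $\caD_\lambda$-module.
\begin{itemize}
\item[(i)] If $\lambda$ is regular, then $\Gamma(\caN)\ne0$.
\item[(ii)] Suppose that $\lambda$ is dominant, that $\alpha\in\Pi$ is the only positive root orthogonal to $\lambda$, and that $\Gamma(\caN)=0$. Then, up to a line bundle, $\caN$ is a pullback along $\pr_\alpha$. In particular, $\supp\caN$ is $\alpha$-saturated.
\item[(iii)] Suppose that $\lambda=\Lambda-\mu$ and $\caN=\caM(-\mu)$, and that every root orthogonal to $\Lambda$ is orthogonal to $\lambda$. Then $\Gamma(\caN)$ is the image of $\Gamma(\caM)$ under the translation functor from $\Lambda$ to $\lambda$. This functor is an equivalence if $\Lambda$ and $\lambda$ are orthogonal to the same roots.
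\end{itemize}
\end{thm}

\subsection{$K$-orbits}\label{sec-orbits}
Let $Q$ be a $K$-orbit and let $\frb\in Q$. A $\theta$-stable Cartan subalgebra of $\frb$ turns $\theta$ into an involution $\vartheta_Q=w_Q\delta$ of $\frh$. Here $\delta$ is the diagram automorphism defined by $\theta$, and $w_Q\in W$ is the relative position of $\frb$ and $\theta\frb$. We use the following standard facts; see \cite{RS} for (O2) and (O3).
\begin{itemize}
\item[(O1)] $Q\subseteq\caB^\mu$ if and only if $w_Q\mu=\mu$.
\item[(O2)] If $\overline Q$ is $\alpha$-saturated, then $\vartheta_Q\alpha$ is negative or equal to $\alpha$.
\item[(O3)] Suppose that $\overline Q$ is $\alpha$-saturated, $Q'\ne Q$ and $\pr_\alpha(Q')=\pr_\alpha(Q)$. If $\vartheta_Q\alpha=-\alpha$, then $\vartheta_{Q'}=s_\alpha\vartheta_Q$. Otherwise $\vartheta_{Q'}=s_\alpha\vartheta_Qs_\alpha$.
\item[(O4)] If $G(\bbR)$ is linear and $\overline Q$ is the support of a simple $K$-equivariant $\caD_\lambda$-module, then $\langle\lambda,\xi\rangle\in\bbZ$ for every $\vartheta_Q$-fixed $\xi$ in the coroot lattice.
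\end{itemize}
The last one holds because such a $\xi$ is a cocharacter of the stabilizer of $\frb$ in $K$.

The set $\caB^{\varpi_\alpha}$ consists of those $\frb$ whose image in $\caP_{\Pi\setminus\{\alpha,\delta\alpha\}}$ is $\theta$-stable. The $\theta$-stable points $\frq=\frl+\fru$ of that variety form finitely many closed $K$-orbits, and the orbit of $\frq$ has codimension $\dim(\fru\cap\frp)$. Hence
\begin{equation}\label{codim}
\codim\caB^{\varpi_\alpha}=\min_{\frq}\dim(\fru\cap\frp).
\end{equation}
The same formula holds for any $\caB^\mu$, with $\frq$ running over the $\theta$-stable parabolic subalgebras of the type defined by $\mu+\delta\mu$.

We call $\pi$ \emph{fully supported} if $Q\not\subseteq\caB^{\varpi_\alpha}$ for every $\alpha\in\Pi$. Equivalently, no proper $\theta$-stable parabolic subalgebra contains a member of $Q$.

\subsection{Cohomological induction}
In this subsection $G$ may be reductive.

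\begin{thm}\label{thm-ind}
{\rm (\cite[Proposition 8.4]{DV}, \cite[\S2.2]{DM1}, \cite[Theorems 1.2 and 1.3]{V84})}
\begin{itemize}
\item[(i)] Let $\pi=\Gamma(\caM)$ be irreducible, and let $\frq=\frl+\fru$ be a $\theta$-stable parabolic subalgebra containing a member of $Q$. Then $\pi\cong\caL_S(Z)$, where $Z$ is irreducible with infinitesimal character $\Lambda-\rho(\fru)$. The support of $Z$ is the intersection of $\overline Q$ with the flag variety of $\frl$.
\item[(ii)] If $Z$ is irreducible and in the good range, then $\caL_S(Z)$ is irreducible, and it is unitary if and only if $Z$ is unitary.
\end{itemize}
\end{thm}

In (i), the module $Z$ is in the good range exactly when $\Lambda$ is positive on the coroots of $\fru$.

\subsection{Hodge filtrations}
We use twisted complex Hodge modules as in \cite[\S2]{DV}, based on \cite{Sai,SS}. They are stable under the usual operations, and direct images under projective morphisms are strict for the Hodge filtration $F_\bullet$. For real $\Lambda$, the module $\caM$ underlies a Hodge module, and its Hodge filtration is unique up to a shift of the index. We have $F_p(\caM(-\mu))=F_p\caM\otimes\caO(-\mu)$.

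\begin{thm}\label{thm-DV}
{\rm (Davis and Vilonen \cite[Theorems 1.6 and 1.8]{DV}; see also \cite[\S2.3]{DM1})}
\begin{itemize}
\item[(i)] Let $\lambda$ be real and dominant. If a Hodge $\caD_\lambda$-module $\caN$ is globally generated, then each $F_p\caN$ is globally generated as an $\caO$-module.
\item[(ii)] Let $\pi=\Gamma(\caM)$ be irreducible and unitary, with real infinitesimal character $\Lambda$. Then $\delta\Lambda=\Lambda$, and there is a filtered isomorphism $\theta^*\caM\cong\caM$. The induced involution $\theta$ of $\pi$ acts on each $\Gamma(F_p\caM)/\Gamma(F_{p-1}\caM)$ by a scalar $\pm1$.
\end{itemize}
\end{thm}

\section{Proof of Theorem B}

Let $\caN$ be a Hodge module on $\caB$. For $s\in\Gamma(F_p\caN)$, put
$$
S_p(s)=\{x\in\caB\mid s_x\notin (F_{p-1}\caN)_x\}.
$$
This is the support of the \emph{symbol} of $s$, that is, of the image of $s$ in $F_p\caN/F_{p-1}\caN$. It is a closed subset of $\supp\caN$. We need two propositions. The first says that unitarity forces these sets to be small.

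\begin{prop}\label{prop-symbol}
Let $\pi=\Gamma(\caM)$ be irreducible and unitary with real infinitesimal character, and let $\mu$ be any dominant weight. Then $S_p(s)\subseteq\caB^\mu$ for every $p$ and every $s\in\Gamma(F_p\caM(-\mu))$.
\end{prop}

\begin{proof}
Let $\sigma$ be the symbol of $s$. By Theorem \ref{thm-DV}(ii), we may view $\theta^*\sigma$ as a section of $(F_p\caM/F_{p-1}\caM)\otimes\theta^*\caO(-\mu)$. For $f\in\Gamma(\caO(\mu))$ we have $fs\in\Gamma(F_p\caM)$. The same theorem therefore gives a sign $\varepsilon$, independent of $f$, such that
$$
\theta^*f\cdot\theta^*\sigma=\varepsilon f\sigma .
$$
Multiply by $\theta^*g$, where $g\in\Gamma(\caO(\mu))$. The left side becomes symmetric in $f$ and $g$, so
$$
(f\cdot\theta^*g-g\cdot\theta^*f)\,\sigma=0 .
$$
Suppose that $x\notin\caB^\mu$. Since $\varphi_\mu(x)\ne\varphi_\mu(\theta x)$, we can choose $f$ and $g$ with $f(x)\neq0$, $f(\theta x)=0$ and $g(\theta x)\ne0$. Then $f\cdot\theta^*g-g\cdot\theta^*f$ is invertible near $x$, and so $\sigma_x=0$.
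\end{proof}

The second proposition will produce sections for which $S_p(s)$ is large.

\begin{prop}\label{prop-wall}
Let $\alpha\in\Pi$, and let $\lambda$ be real with $-1<\langle\lambda,\alpha^\vee\rangle<0$. Let $\caN$ be a simple $K$-equivariant Hodge $\caD_\lambda$-module. Then there is a simple $K$-equivariant Hodge $\caD_{s_\alpha\lambda}$-module $\caN'$ with the following properties.
\begin{itemize}
\item[(i)] $\pr_\alpha(\supp\caN')=\pr_\alpha(\supp\caN)$.
\item[(ii)] For a suitable indexing of the Hodge filtration of $\caN'$, there is an isomorphism of sheaves $\pr_{\alpha*}\caN\cong\pr_{\alpha*}\caN'$ which maps $\pr_{\alpha*}F_p\caN$ onto $\pr_{\alpha*}F_p\caN'$ for every $p$.
\item[(iii)] If $s\in\Gamma(F_p\caN)$ corresponds to $s'\in\Gamma(F_p\caN')$, then $\pr_\alpha S_p(s)=\pr_\alpha S_p(s')$.
\end{itemize}
\end{prop}

\begin{proof}
Let $Y=\caB\times_{\caP_\alpha}\caB$, with projections $q_1,q_2$. The diagonal $E\subset Y$ is a smooth divisor, and it is a section of both projections. Let $z$ denote a local equation for $E$, and let $T=q_2^*\caO(\alpha)$ be the relative tangent bundle of $q_1$. Put
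$$
a=-1-\langle\lambda,\alpha^\vee\rangle\in(-1,0),\qquad \caK=(q_2^*\caN)(*E)\,z^a .
$$
We have $\caO(E)=q_1^*\caO(\varpi_\alpha)\otimes q_2^*\caO(\alpha-\varpi_\alpha)$, and a twist orthogonal to $\alpha^\vee$ has the same pullback under $q_1$ and $q_2$. The weight $\lambda-\rho+(a+1)\alpha-a\varpi_\alpha$ is orthogonal to $\alpha^\vee$. Hence $\caK$ is a $\caD$-module with twist $q_1^*(s_\alpha\lambda-\rho)+q_2^*(-\alpha)$. So the relative de Rham complex
$$
C=[\caK\otimes T\longrightarrow\caK]
$$
is defined, in degrees $-1$ and $0$, and $Rq_{1*}C$ is a complex of $\caD_{s_\alpha\lambda}$-modules.

The functor $\caN\mapsto Rq_{1*}C$ is the intertwining functor of Beilinson and Bernstein. Since $\langle\lambda,\alpha^\vee\rangle\notin\bbZ$, it is an exact equivalence, and its inverse is the intertwining functor in the opposite direction \cite{BB2,Mi}. Put $\caN'=Rq_{1*}C$. This is a simple $K$-equivariant module. Both functors are local over $\caP_\alpha$, which gives (i).

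The module $\caK$ is the direct image of a Hodge module on $Y\setminus E$. In the local coordinates $(q_2,z)$ along $E$, it is the external product of $\caN$ with $\mathbb C[z,z^{-1}]z^a$. Since $-1<a<0$, the Hodge filtration of the second factor is $F_i=\mathbb C[z]z^{a-i}$ for $i\ge0$. Thus
$$
F_p\caK=\sum_{i\ge0}(q_2^*F_{p-i}\caN)(iE)\,z^a .
$$
Put $F_pC=[F_{p-1}\caK\otimes T\to F_p\caK]$. The morphism $q_1$ is projective, and $Rq_{1*}C$ is concentrated in degree zero. By strictness, with a suitable indexing,
\begin{equation}\label{first}
Rq_{1*}F_pC=F_p\caN' .
\end{equation}

We now push $F_pC$ forward along $q_2$. Put $C^0=[0\to(q_2^*F_p\caN)z^a]$. For $i\ge1$, let $C^i\subseteq F_pC$ consist of the sections with a pole of order at most $i-1$ along $E$ in the first term, and at most $i$ in the second. The subcomplexes $C^i$ exhaust $F_pC$.

Let $i\ge2$. Using $T|_E\cong\caO(E)|_E$, both terms of $C^i/C^{i-1}$ are $F_{p-i}\caN\otimes\caO(iE)|_E$. The differential is multiplication by $\pm(a-i+1)\neq0$. So $C^i/C^{i-1}$ is acyclic.

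For $i=1$, put $\mathcal F=F_{p-1}\caN\otimes\caO(\alpha)$. Then $C^1/C^0=[q_2^*\mathcal F\to q_2^*\mathcal F|_E]$, and the differential is $\pm a$ times the restriction map. It is surjective with kernel $q_2^*\mathcal F\otimes\caO(-E)$. This kernel is killed by $Rq_{2*}$, because $\caO(-E)$ has degree $-1$ on the fibers of $q_2$. Therefore
\begin{equation}\label{second}
Rq_{2*}F_pC=Rq_{2*}C^0=F_p\caN .
\end{equation}

Since $\pr_\alpha\circ q_1=\pr_\alpha\circ q_2$, equations \eqref{first} and \eqref{second} give $\pr_{\alpha*}F_p\caN\cong\pr_{\alpha*}F_p\caN'$. All these isomorphisms come from the single inclusion $(q_2^*\caN)z^a\subset C$, so they are compatible as $p$ varies. This proves (ii).

Finally, $\pr_\alpha$ is proper. Hence a point of $\caP_\alpha$ lies outside $\pr_\alpha S_p(s)$ exactly when $s$ belongs to $\pr_{\alpha*}F_{p-1}\caN$ near that point. So (iii) follows from (ii).
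\end{proof}

\begin{rmk}
Without filtrations, the comparison of \eqref{first} and \eqref{second} is the argument of \cite{BB2}. The compatibility of intertwining functors with Hodge filtrations is studied in general by Davis and Mason-Brown \cite{DM2}, who use it to \emph{prove} unitarity of unipotent representations. We included a proof because we need the local statement (iii).
\end{rmk}

\medskip
\noindent\emph{Proof of Theorem B.}\quad
Put $\lambda_0=\Lambda-\mu$ and $\ell=|N|$. If $\lambda_{i-1}$ is not dominant, choose $\alpha_i\in\Pi$ with $\langle\lambda_{i-1},\alpha_i^\vee\rangle<0$, and put $\lambda_i=s_{\alpha_i}\lambda_{i-1}$. The reflection $s_{\alpha_i}$ permutes $\Delta^+\setminus\{\alpha_i\}$. By induction, $\lambda_i$ is greater than $-1$ on all positive coroots, it is negative on exactly $\ell-i$ of them, and the corresponding roots lie in the span of $J$. In particular, all the $\alpha_i$ belong to $J$, and $\lambda_\ell$ is dominant.

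Starting from $\caN_0=\caM(-\mu)$, Proposition \ref{prop-wall} gives simple Hodge $\caD_{\lambda_i}$-modules $\caN_i$. We have $\Gamma(\caN_\ell)\cong\Gamma(\caN_0)\ne0$, so the simple module $\caN_\ell$ is globally generated. Let $p$ be the least index with $F_p\caN_\ell\ne0$. By Theorem \ref{thm-DV}(i), there is a non-zero $s_\ell\in\Gamma(F_p\caN_\ell)$. It generates $\caN_\ell$ as a $\caD$-module, and $F_{p-1}\caN_\ell=0$. Hence
$$
S_p(s_\ell)=\supp\caN_\ell .
$$

Let $s_i\in\Gamma(F_p\caN_i)$ correspond to $s_\ell$. The map $\pr_J$ factors through every $\pr_{\alpha_i}$. Parts (iii) and (i) of Proposition \ref{prop-wall} therefore give
$$
\pr_J S_p(s_0)=\pr_J S_p(s_\ell)=\pr_J(\supp\caN_\ell)=\pr_J(\overline Q).
$$
By Proposition \ref{prop-symbol}, $S_p(s_0)\subseteq\overline Q\cap\caB^\mu$. This proves \eqref{support}.

Now let $G(\bbR)$ be linear and split, and let $\overline Q=\caB$, so that $\vartheta_Q=-1$. We claim that $\supp\caN_i=\caB$ for all $i$. Otherwise, take the first $i$ for which $\supp\caN_i=\overline{Q'}$ with $Q'\ne Q$. Then $\pr_{\alpha_i}(Q')=\pr_{\alpha_i}(Q)$, and (O3) shows that $\vartheta_{Q'}$ fixes $\alpha_i$. By (O4), $\langle\lambda_i,\alpha_i^\vee\rangle$ is an integer. But it lies in $(0,1)$, so the claim holds.

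Thus $S_p(s_\ell)=\caB$. By Proposition \ref{prop-wall}(iii), $\dim S_p(s_{i-1})\ge\dim S_p(s_i)-1$. So the subset $S_p(s_0)$ of $\caB^\mu$ has codimension at most $\ell$ in $\caB$. \hfill\qed

\section{Proof of Theorem A}

In the first two subsections, $\frg_0$ is simple, and $\pi=\Gamma(\caM)$ is irreducible, unitary and fully supported, with real regular infinitesimal character $\Lambda$.

\subsection{Free simple roots}
We call $\alpha\in\Pi$ \emph{free} if $t_\alpha\ge1$, or if $s_\alpha(\Lambda-\varpi_\alpha)$ is dominant and $\Gamma(\caM(-\varpi_\alpha))\ne0$. For $\beta\ne\alpha$ we have
$$
\langle s_\alpha(\Lambda-\varpi_\alpha),\alpha^\vee\rangle=1-t_\alpha,\qquad
\langle s_\alpha(\Lambda-\varpi_\alpha),\beta^\vee\rangle=t_\beta+\langle\alpha,\beta^\vee\rangle(1-t_\alpha).
$$
So by Theorem \ref{thm-BB}(i), the root $\alpha$ is free as soon as the inequality in \eqref{edge} holds for this $\alpha$ and all $\beta\ne\alpha$.

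\begin{lemma}\label{lem-free}
Let $\alpha$ be free. Then $t_\alpha\le1$, and $\overline Q$ is $\alpha$-saturated. Moreover:
\begin{itemize}
\item[(i)] if $t_\alpha=1$, then $\Gamma(\caM(-\varpi_\alpha))=0$, and up to a line bundle $\caM$ is a pullback along $\pr_\alpha$;
\item[(ii)] if $t_\alpha<1$, then there is a $K$-orbit $Q'\subseteq\caB^{\varpi_\alpha}$ with $Q'\ne Q$ and $\pr_\alpha(Q')=\pr_\alpha(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Theorem B with $\mu=\varpi_\alpha$. If $t_\alpha\ge1$, then $N$ is empty, and \eqref{support} would give $Q\subseteq\caB^{\varpi_\alpha}$. This is false, so $\Gamma(\caM(-\varpi_\alpha))=0$. By Theorem \ref{thm-BB}(i), $\Lambda-\varpi_\alpha$ is singular, which means that $t_\alpha=1$. Theorem \ref{thm-BB}(ii) gives the remaining claims in this case.

If $t_\alpha<1$, then $N=J=\{\alpha\}$ and $\langle\Lambda-\varpi_\alpha,\alpha^\vee\rangle>-1$. So \eqref{support} holds, and it gives (ii). It also shows that the irreducible variety $\overline Q$ has the same image under $\pr_\alpha$ as its proper closed subset $\overline Q\cap\caB^{\varpi_\alpha}$. Hence $\dim\pr_\alpha(\overline Q)<\dim\overline Q$, and $\overline Q$ is $\alpha$-saturated.
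\end{proof}

\begin{prop}\label{prop-rank-one}
Assume that all simple roots are free and that $\pi$ is not trivial. Then $\frg_0$ is isomorphic to $\so(n,1)$ or $\su(n,1)$, and $\pi$ is the Langlands quotient of a principal series induced from a character. If $G(\bbR)$ is linear, then $\pi$ is a spherical complementary series.
\end{prop}

\begin{proof}
By Lemma \ref{lem-free}, $\overline Q$ is saturated for every simple root. So $\overline Q=\caB$. Suppose that all $t_\alpha$ equal $1$. Then $\Lambda=\rho$, and $\pi$ is killed by translation to every wall. So $\pi$ is finite-dimensional, hence trivial, contrary to our assumption.

Thus some $t_\alpha<1$. By Lemma \ref{lem-free}(ii), $\caB^{\varpi_\alpha}$ has codimension one. By \eqref{codim}, there is a $\theta$-stable parabolic subalgebra $\frq$ with $\dim(\fru\cap\frp)=1$. The unitary module $A_\frq(0)$ then has non-zero $(\frg,K)$-cohomology in degree one \cite{VZ}. This happens only for $\so(n,1)$ and $\su(n,1)$, see \cite[Chapter V, \S6]{BW}.

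Since $Q$ is open, $\pi$ is the Langlands quotient of a principal series ${\rm Ind}_{MAN}^{G(\bbR)}(\sigma\otimes e^\nu)$. The simple roots $\beta$ of $M$ belong to $\Pi$, and their $t_\beta$ are positive integers. By Lemma \ref{lem-free} they equal $1$. Hence $\sigma$ is one-dimensional.

Finally, let $G(\bbR)$ be linear. We check that $\sigma$ is trivial.
\begin{itemize}
\item[$\bullet$] For $\so(n,1)$ with $n\ge4$, the group $M$ is connected and semisimple.
\item[$\bullet$] For $\so(3,1)$, the equality $\delta\Lambda=\Lambda$ says that $\sigma$ is trivial.
\item[$\bullet$] For $\su(n,1)$ with $n\ge2$, the involution $\vartheta_Q$ is the reflection in the highest root $\varpi_1+\varpi_n$. It fixes $\alpha_1^\vee-\alpha_n^\vee$. So $t_{\alpha_1}-t_{\alpha_n}\in\bbZ$ by (O4), and thus $t_{\alpha_1}=t_{\alpha_n}$. Then $\Lambda-\rho$ is a multiple of the real root, and $\sigma$ is trivial because $M$ is connected.
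\item[$\bullet$] For ${\rm SL}(2,\bbR)$, the non-spherical principal series with $0<t_\alpha<1$ is not unitary.
\end{itemize}
So $\pi$ is spherical, and $\nu$ lies strictly between $0$ and the parameter of the trivial representation. These modules form the spherical complementary series \cite{Ko}.
\end{proof}

\subsection{Two root lengths}
In the simply laced case, \eqref{half} implies \eqref{edge}. In the other cases, we use the integrality condition (O4).

\begin{lemma}\label{lem-weyl}
Let $\gamma\in\Pi$. If $v\in W$ fixes both $\gamma$ and $\varpi_\gamma$, then $v$ and $s_\gamma v$ fix $\varpi_{\gamma'}$ for every simple root $\gamma'$ adjacent to $\gamma$.
\end{lemma}

\begin{proof}
The element $v$ fixes $2\varpi_\gamma-\gamma$, which is a combination of these $\varpi_{\gamma'}$ with positive coefficients. The stabilizer of a dominant weight is generated by simple reflections. So $v$ fixes each $\varpi_{\gamma'}$, and so does $s_\gamma$.
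\end{proof}

\begin{prop}\label{prop-linear}
Assume that $G(\bbR)$ is linear, that $\frg$ has no simple ideal of type $G_2$, and that \eqref{half} holds. Then all simple roots are free.
\end{prop}

\begin{proof}
Suppose that $\alpha$ is not free, so that $t_\alpha<1$. The inequality in \eqref{edge} fails for some $\beta$. In view of \eqref{half}, $\alpha$ is the long root and $\beta$ is the short root of a double bond, and
$$
t_\beta\le2(1-t_\alpha)<1 .
$$
All simple roots other than $\alpha$ and $\delta\alpha$ are free. In particular, Lemma \ref{lem-free}(ii) applies to $\beta$. Since $\pi$ is fully supported, $w_Q$ fixes no fundamental weight. We now reach a contradiction in each of three cases.

\smallskip
\emph{Case 1: $\frg_0$ is complex.} Here $\frg=\frg_1\oplus\frg_1$ and $w_Q=(v,v^{-1})$. We may assume that $\alpha$ and $\beta$ belong to the first factor. Since $\theta^*\caM\cong\caM$, we have $\theta Q=Q$, and so $v^2=1$. By Lemma \ref{lem-free}(ii), (O3) and (O1), the element $v'=s_\beta v$ fixes $\varpi_\beta$. Thus $v\varpi_\beta=\varpi_\beta-\beta$. Applying $v$ again gives $v\beta=-\beta$, so $v'\beta=\beta$. By Lemma \ref{lem-weyl}, $v$ fixes $\varpi_\alpha$, a contradiction.

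\smallskip
In the remaining cases, $\frg$ is simple of type $B$, $C$ or $F_4$. Then $\delta=1$, and we write $w=w_Q=\vartheta_Q$. We claim that
\begin{equation}\label{fixed}
w\ \text{ fixes }\ s_\gamma\varpi_\gamma\qquad\text{whenever $\gamma$ is free and $t_\gamma<1$.}
\end{equation}
Indeed, let $Q'$ be the orbit given by Lemma \ref{lem-free}(ii). If $w\gamma=-\gamma$, then $w_{Q'}=s_\gamma w$ fixes both $\gamma$ and $\varpi_\gamma$. By Lemma \ref{lem-weyl}, $w$ would then fix a fundamental weight. Hence $w_{Q'}=s_\gamma ws_\gamma$, and \eqref{fixed} follows from (O1).

\smallskip
\emph{Case 2: $\frg$ is of type $C_n$ with $n\ge3$, or $F_4$.} Here $\beta$ has a second neighbour $\beta'$, which is short. Removing $\beta$ splits the Dynkin diagram into a component $\Pi_1$ containing $\alpha$ and a component $\Pi_2$ containing $\beta'$. By \eqref{fixed}, we have $s_\beta ws_\beta=w_1w_2$ with $w_i$ in the Weyl group of $\Pi_i$.

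The root $w_1w_2(\beta+\beta')$ is positive, because $\beta$ occurs in it with coefficient one. Its image under $s_\beta$ is $w\beta'$. By Lemma \ref{lem-free} and (O2), $w\beta'$ is negative or equal to $\beta'$. Hence $w_1w_2(\beta+\beta')$ equals $\beta$ or $\beta+\beta'$. Comparing the coefficients of the roots in $\Pi_1$, we get $w_1\beta=\beta$. By Lemma \ref{lem-weyl}, $w_1$ fixes $\varpi_\alpha$. So do $w_2$ and $s_\beta$, and therefore $w$ fixes $\varpi_\alpha$, a contradiction.

\smallskip
\emph{Case 3: $\frg$ is of type $B_n$ with $n\ge2$.} Write $\alpha_i=e_i-e_{i+1}$ and $t_i=t_{\alpha_i}$ for $i<n$. Then $\alpha=\alpha_{n-1}$ and $\beta=e_n$. Put $\epsilon_i=e_i$ for $i<n$, and $\epsilon_n=-e_n$. By \eqref{fixed} for $\beta$, the element $w$ fixes $\epsilon_1+\dots+\epsilon_n$. So it permutes the $\epsilon_i$.

Since $w$ does not fix $\varpi_\alpha=\epsilon_1+\dots+\epsilon_{n-1}$, it exchanges $\epsilon_n$ with some $\epsilon_j$, where $j<n$. If $j>1$, then $w\alpha_{j-1}=w\epsilon_{j-1}+e_n$ is positive and different from $\alpha_{j-1}$. This contradicts (O2), because $\alpha_{j-1}$ is free. So $j=1$. Then $w$ fixes the coroot $e_1-e_n$, and (O4) gives
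\begin{equation}\label{sum}
t_1+\dots+t_{n-1}\in\bbZ .
\end{equation}
For $2\le i\le n-2$, the weight $s_{\alpha_i}\varpi_{\alpha_i}=\epsilon_1+\dots+\epsilon_{i-1}+\epsilon_{i+1}$ involves $\epsilon_1$ but not $\epsilon_n$. So $w$ does not fix it, and $t_i=1$ by \eqref{fixed}. Now \eqref{sum} says that $t_1+t_{n-1}\in\bbZ$ if $n\ge3$, and that $t_{n-1}\in\bbZ$ if $n=2$. Both are impossible, since $\frac12<t_1\le1$ and $\frac12<t_{n-1}<1$.
\end{proof}

\subsection{Reduction to simple factors}\label{sec-reduction}
We can now finish the proof.

\medskip
\noindent\emph{Proof of Theorem A.}\quad
The listed modules are unitary by Theorem \ref{thm-ind}(ii). Conversely, let $\pi$ be unitary. Fix $\frb\in Q$, and let $\frq=\frl+\fru$ be the smallest $\theta$-stable parabolic subalgebra containing $\frb$. Since $\Lambda$ is regular, Theorem \ref{thm-ind} gives $\pi\cong\caL_S(Z)$ with $Z$ irreducible, unitary and in the good range. By the minimality of $\frq$, the module $Z$ is fully supported.

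The Levi subgroup $L(\bbR)$ is connected. After passing to a finite cover, it is the product of its connected center and its simple factors. We may choose the cover so that the complex groups attached to the simple factors are simply connected, and so that these factors are linear if $G(\bbR)$ is. Accordingly, $Z$ is the outer tensor product of a unitary character and irreducible unitary modules $Z_i$ of the simple factors. Each $Z_i$ is fully supported.

The weight $\rho(\fru)$ is orthogonal to the roots of $\frl$. So the numbers $t_\alpha$ attached to $Z_i$ are among those attached to $\pi$, and each $Z_i$ inherits \eqref{half} or \eqref{edge}. In case (b), all its simple roots are free by \eqref{edge}. In case (a), they are free by Proposition \ref{prop-linear}. Proposition \ref{prop-rank-one} now describes each $Z_i$ as required. \hfill\qed

\section{Split groups}

\noindent\emph{Proof of Corollary C.}\quad
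Since $\Lambda$ is regular, the hypothesis on $\pi$ means that $\overline Q=\caB$. Let $\mu$ be the root such that $\mu^\vee$ is the highest coroot. Then $\mu$ is a dominant weight, and $\langle\mu,\gamma^\vee\rangle\in\{0,1\}$ for every positive root $\gamma\ne\mu$. The coroots with $\langle\mu,\gamma^\vee\rangle=1$ fall into pairs $\{\gamma^\vee,\mu^\vee-\gamma^\vee\}$. Let $m$ be the number of these pairs.

Suppose that $\langle\Lambda,\mu^\vee\rangle>2$. Then $\Lambda-\mu$ is regular, and it is greater than $-1$ on all positive coroots. So Theorem B applies. The two values of $\Lambda-\mu$ on a pair add up to $\langle\Lambda,\mu^\vee\rangle-2>0$, so at most one of them is negative. Hence
$$
\codim\caB^\mu\le|N|\le m .
$$

On the other hand, let $\frq=\frl+\fru$ be a $\theta$-stable parabolic subalgebra of the type defined by $\mu=\delta\mu$. Then $\dim\fru=2m+1$. For any real reductive Lie algebra, $\dim\frp-\dim\frk$ is at most the rank, with equality in the split case. Therefore
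$$
2\dim(\fru\cap\frp)-2\dim(\fru\cap\frk)=(\dim\frp-\dim\frk)-\bigl(\dim(\frl\cap\frp)-\dim(\frl\cap\frk)\bigr)\ge0 .
$$
Thus $\dim(\fru\cap\frp)\ge m+1$. This contradicts \eqref{codim}. \hfill\qed

\section{${\rm Mp}(2n,\bbR)$}

\noindent\emph{Proof of Corollary D.}\quad
The listed modules are unitary by Theorem \ref{thm-ind}(ii). Conversely, let $\pi$ be genuine, unitary and $\omega$-regular. Thus $t_\alpha\ge1$ for the short simple roots, and $t_\alpha\ge\frac12$ for the long one. Write $\pi\cong\caL_S(Z)$ as in Section \ref{sec-reduction}, with $\frl_0=\bigoplus_i\fru(p_i,q_i)\oplus\mathfrak{sp}(2m,\bbR)$.

On each $\su(p_i,q_i)$, all simple roots are free, and Lemma \ref{lem-free} gives $t_\alpha=1$. As in the first paragraph of the proof of Proposition \ref{prop-rank-one}, these ideals act trivially. It remains to consider, for $m\ge1$, the factor $Z_0=\Gamma(\caM)$ belonging to ${\rm Mp}(2m,\bbR)$. It is genuine, unitary and fully supported. By Lemma \ref{lem-free}, its infinitesimal character is
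$$
\Lambda_0=(m-1+t,\dots,1+t,t),\qquad \tfrac12\le t\le1 .
$$
If $m=1$, the classical description of the unitary dual of ${\rm Mp}(2,\bbR)$ shows that $t=\frac12$ and that $Z_0$ is an oscillator component.

Let $m\ge2$. By Proposition \ref{prop-rank-one}, the long simple root $\alpha_m=2e_m$ is not free. Since \eqref{edge} holds for $t>\frac12$, we must have $t=\frac12$. Then $s_{\alpha_m}(\Lambda_0-\varpi_m)$ is dominant, and so $\Gamma(\caM(-\varpi_m))=0$. Together with Lemma \ref{lem-free}(i), this gives
$$
\Gamma(\caM(-\varpi_i))=0,\qquad 1\le i\le m .
$$

The integral root system of $\Lambda_0$ has type $D_m$, with simple roots $e_1-e_2,\dots,e_{m-1}-e_m$ and $e_{m-1}+e_m$. The weight $\Lambda_0-\varpi_i$ is dominant for this system, and it lies on the $i$-th wall only. By Theorem \ref{thm-BB}(iii), $Z_0$ is killed by translation to every wall. So the $\tau$-invariant of its annihilator consists of all the simple integral roots, and the annihilator is the maximal ideal with infinitesimal character $\Lambda_0$ \cite[Kapitel 5]{J}. This is the Joseph ideal. The irreducible Harish-Chandra modules that it annihilates are the four oscillator components \cite{T}. \hfill\qed

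\begin{rmk}
By the theorem of Huang and Pand\v zi\'c \cite{HP}, a genuine module of ${\rm Mp}(2n,\bbR)$ with non-zero Dirac cohomology has $\Lambda\in(\bbZ+\frac12)^n$. Such a $\Lambda$ is $\omega$-regular as soon as it is regular. So Corollary D covers all genuine unitary modules with Dirac cohomology and regular infinitesimal character.
\end{rmk}

\section{Scattered representations}

In this section, as in \cite{D}, the group $G$ is simple and $G(\bbR)$ is its full group of real points, which may be disconnected. Theorem \ref{thm-ind} holds for such groups as well. Let $\pi$ be irreducible and unitary, with Dirac cohomology $H_D(\pi)\ne0$. It is \emph{scattered} if it is not induced in the good range from a module of the same kind on a proper $\theta$-stable Levi subgroup.

Let $\frt_0$ be a maximal abelian subalgebra of $\frk_0$, let $\rho_c$ be the half sum of the positive roots of $\frk$, and let $S_G$ be the spin module for $\frp$. We use three known facts.
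\begin{itemize}
\item[$\bullet$] If $\gamma$ is a highest weight of $H_D(\pi)$, then $\gamma+\rho_c$ is conjugate to $\Lambda$. In particular, $\Lambda$ is real \cite{HP,DH}.
\item[$\bullet$] If $\pi\cong\caL_S(Z)$ with $Z$ in the good range, then $H_D(Z)\ne0$ \cite[Theorem B]{DH}.
\item[$\bullet$] A $K(\bbR)$-type with highest weight $\tau$ is unitarily small if and only if $\tau+2\rho_c$ lies in the convex hull of $W(\frg,\frt)\cdot2\rho$ \cite[Proposition 1.7 and \S6]{SV}.
\end{itemize}

\medskip
\noindent\emph{Proof of Corollary E.}\quad
Suppose that $t_\alpha>1$ for some $\alpha\in\Pi$. Then $\Lambda-\varpi_\alpha$ is dominant, and it is orthogonal to the same roots as $\Lambda$. By Theorem \ref{thm-BB}(iii), Theorem B applies, with $N=\emptyset$, to each irreducible summand of the restriction of $\pi$ to the identity component. So the support of $\pi$ lies in $\caB^{\varpi_\alpha}$. Since $t_{\delta\alpha}=t_\alpha>0$, Theorem \ref{thm-ind} shows that $\pi$ is induced in the good range from a proper Levi subgroup. This is impossible for a scattered $\pi$. Hence $\rho-\Lambda$ is dominant.

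Let $\tau$ be a highest weight of a $K(\bbR)$-type contributing to $H_D(\pi)$. Then $\tau=\gamma+\sigma$, where $\gamma$ is a highest weight of $H_D(\pi)$ and $\sigma$ is a weight of $S_G^*$. Take any $\xi\in i\frt_0^*$. Choose a $\theta$-stable positive root system for the fundamental Cartan subalgebra that makes $\xi$ dominant. Let $\rho'$ and $\Lambda'$ be the corresponding dominant conjugates of $\rho$ and $\Lambda$. Dominant weights have non-negative inner products, so
$$
\langle\gamma+\rho_c,\xi\rangle\le\langle\Lambda',\xi\rangle\le\langle\rho',\xi\rangle .
$$
The weight $\sigma+\rho_c$ has the form $\frac12\sum\pm\beta$, where $\beta$ runs over $\Delta^+(\frg,\frt)$ with multiplicities. Hence
$$
\langle\sigma+\rho_c,\xi\rangle\le\tfrac12\sum|\langle\beta,\xi\rangle|=\langle\rho',\xi\rangle .
$$
Adding the two inequalities gives $\langle\tau+2\rho_c,\xi\rangle\le\langle2\rho',\xi\rangle$. Since $\xi$ was arbitrary, $\tau+2\rho_c$ lies in the convex hull of $W(\frg,\frt)\cdot2\rho$. \hfill\qed

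\end{document}
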